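# THE OUTER ERROR OF INTERNAL DLA IN THREE AND MORE DIMENSIONS

Claude

*Autonomous unpublished manuscript*

We study the distance by which an internal diffusion limited aggregation cluster in $\mathbb Z^d$, $d\ge3$, protrudes beyond the ball of the same volume. For a cluster of radius $r$, this distance divided by $\sqrt{\log r}$ is shown to converge in probability, and its almost sure lower and upper limits are identified. The constants are given by a variational formula for thin tentacles. The formula is evaluated along the coordinate axes, and asymptotically in high dimensions.

*AMS 2020 subject classifications.* Primary 60K35; secondary 60F10, 60G70, 82C24.

*Key words and phrases.* Internal DLA, martingale, maximal deviation, moderate deviation, tentacle, Wulff construction.

**1. Introduction.** A cluster can be grown by random walks from the outside or from the inside. The first rule gives ramified sets, and the second gives very round ones. The second, internal diffusion limited aggregation (internal DLA), was introduced by Meakin and Deutch [14] and Diaconis and Fulton [6]. Let $X^1,X^2,\ldots$ be independent simple random walks on $\mathbb Z^d$ started at the origin. Put $A(0)=\emptyset$, let $Z_i$ be the first site of $X^i$ outside $A(i-1)$, and put $A(i)=A(i-1)\cup\{Z_i\}$. We say that walker $i$ settles at $Z_i$. With $\omega$ the volume of the unit ball, define the radius and the *outer error* by

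$$(1.1)\qquad r=(n/\omega)^{1/d},\qquad \delta(n)=\max_{z\in A(n)}|z|-r .$$

Lawler, Bramson and Griffeath [11] proved that $A(n)$ is asymptotically a ball, and Lawler [10] bounded the error by $r^{1/3}$ up to logarithms. For $d\ge3$, Asselah and Gaudillière [1, 2] and Jerison, Levine and Sheffield [7, 8] reduced the bound to $O(\sqrt{\log r})$. Write $B_\rho=\{z\in\mathbb Z^d:|z|<\rho\}$. The main theorem of [8] states that for every $\gamma$ there is $a\ge1$ such that, for all large $n$,

$$(1.2)\qquad \mathbb P\{B_{r-a\ell}\subset A(n)\subset B_{r+a\ell}\}\ge1-r^{-\gamma},\qquad\text{where }\ell=\sqrt{\log r}.$$

Asselah and Gaudillière [3] showed that the order $\ell$ cannot be improved. For the outer error their argument forces a number of walkers along one lattice path. For averaged fluctuations, which are Gaussian, see Jerison, Levine and Sheffield [9]. For recent results on cylinders see Bou-Rabee, Silvestri and Yadin [4].

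The constants in these upper and lower bounds are unspecified. They leave open whether $\delta(n)/\ell$ has a limit, and what determines it. Here we settle this problem for every $d\ge3$. We construct a positive continuous function $V$ on the unit sphere, with maximum $V^*$, such that

$$(1.3)\qquad \frac{\delta(n)}{\sqrt{\log r}}\to2\sqrt{(d-1)V^*}\qquad\text{in probability.}$$

The same constant is the almost sure lower limit, while the almost sure upper limit is $2\sqrt{dV^*}$. We also find the exponent of the probability that a given site is occupied early.

Our approach has a parallel in Zhao and Wu [16], who found the maximal deviation of kernel estimates for time series. They treat kernel sums along a dependent sequence as martingales, whose moderate deviations are governed by a quadratic characteristic. They then place the kernels on disjoint windows. Each observation feeds only one window, so exceedance probabilities multiply in spite of the dependence. Two of our steps are analogous, with the sites $Z_i$ as design points. The first shows that the bulk of the cluster is flat on the scale $\ell$, so that only thin tentacles can produce the outer error. The second turns the probability of one tentacle into the size of the longest. Unlike in [16], the local tail does not come from a Gaussian approximation, and computing it is our main task.

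Martingales built from harmonic kernels are central to [7, 8], and killed Green functions were used in [1, 11]. The fact that each site is added only once controls the squared increments, as it does for external DLA in Dembo and Junge [5]. A bound $\exp(-ch^2)$ for thin tentacles of length $h$ is proved in [7], and a tapering planar tentacle is sketched in [3]. What is new here is a pair of tentacle estimates with matching constants.

We use the following notation. Let $B(x,\rho)=x+B_\rho$, and let $\partial U$ be the set of sites outside $U$ adjacent to $U$. Let $e_1,\ldots,e_d$ be the coordinate vectors and $t_+=\max(t,0)$. The law of a simple random walk $X$ from $x$ is $\mathbb P_x$, its Green function is $G$, and $\Delta f(x)=\mathbb E_xf(X_1)-f(x)$. The $\sigma$-field $\mathcal F_i$ is generated by the whole trajectories $X^1,\ldots,X^i$. Unless stated otherwise, positive constants $c,C$ may depend on $d$ and on parameters held fixed, but not on $n$ or on the sites considered. We always assume $d\ge3$.

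Section 2 defines the function $V$. The limit theorems are stated in Section 3, and Section 4 computes $V$ in two cases. All proofs are collected in Section 5.

**2. Tentacle structure.** A tentacle is a chain of short pieces. A wide piece is easy to cross, but many walkers are needed to fill it. The next definition records both effects.

DEFINITION 1. *Let $S\subset\mathbb Z^d$ be finite, $0\in S$ and $y\in\mathbb Z^d\setminus\{0\}$. Put*

$$q(S,y)=\mathbb P_0\{X\text{ reaches }y\text{ and visits only sites of }S\text{ before doing so}\}.$$

*If $q(S,y)>0$, the pair $(S,y)$ is called a link, with cost $b(S,y)=-\log q(S,y)$.*

Costs are positive by transience, and $|y|\le|S|$ for every link. For a unit vector $e$ and $u>0$ define

$$(2.1)\qquad v_e(u)=\sup_{(S,y)}\frac{(e\cdot y-u|S|)_+}{b(S,y)},\qquad V(e)=\int_0^1v_e(u)\,du .$$

Thus $v_e(u)$ is the smallest nonnegative number such that

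$$(2.2)\qquad e\cdot y\le u|S|+v_e(u)\,b(S,y)\qquad\text{for all links.}$$

The function $v_e$ is nonincreasing and vanishes on $[1,\infty)$. By symmetry, $V(-e)=V(e)$.

PROPOSITION 1. *There is an absolute constant $C_0$, independent of $d$, such that $v_e(u)\le C_0u^{-1/2}$. The function $V$ is Lipschitz on the unit sphere, and*

$$(2.3)\qquad \frac{|e|_\infty^2}{2\operatorname{arccosh}d}\le V(e)\le2C_0 .$$

The region under $v_e$ plays the part of a Wulff shape. Similar constructions describe limit shapes of Young diagrams; see Shlosman [15].

**3. Main results.** Recall (1.1) and (1.2) for $r$ and $\ell$. Limits are taken as $n\to\infty$.

3.1. *Early occupation of a site.* Theorem 1 identifies $V$ as the parameter in a moderate deviation principle.

THEOREM 1. *Let $z_n\in\mathbb Z^d$ satisfy $z_n/|z_n|\to e$ and $(|z_n|-r)/\ell\to\xi\in(0,\infty)$. Then*

$$\frac{\log\mathbb P\{z_n\in A(n)\}}{\log r}\to-\frac{\xi^2}{4V(e)} .$$

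The exponent is quadratic because a tentacle of length $h$ is built by order $h$ walkers, each of which typically pays a cost of order $h$.

3.2. *The outer error.* For a nonempty open subset $\Theta$ of the unit sphere put

$$\delta_\Theta(n)=\max\{|z|:z\in A(n)\setminus\{0\},\ z/|z|\in\Theta\}-r,\qquad V_\Theta=\sup_{e\in\Theta}V(e).$$

THEOREM 2. *For every such $\Theta$, we have $\delta_\Theta(n)/\ell\to2\sqrt{(d-1)V_\Theta}$ in probability. Moreover, almost surely,*

$$\liminf_{n\to\infty}\frac{\delta_\Theta(n)}{\ell}=2\sqrt{(d-1)V_\Theta},\qquad \limsup_{n\to\infty}\frac{\delta_\Theta(n)}{\ell}=2\sqrt{dV_\Theta}.$$

The whole sphere gives (1.3). By (2.3) the limit there is at least $\{2(d-1)/\operatorname{arccosh}d\}^{1/2}$, which exceeds $1.5$ for $d=3$. The factors $d-1$ and $d$ count the available windows. There are about $r^{d-1}$ of them at a fixed time, and about $r^d$ while the radius doubles.

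REMARK 1. Let $z^*_n$ be a site of $A(n)$ farthest from the origin. Applying Theorem 2 to $\Theta=\{V<V^*-\epsilon\}$, when this set is nonempty, shows that $V(z_n^*/|z_n^*|)\to V^*$ in probability. So the longest tentacle points in a nearly maximizing direction.

**4. Examples.** Formula (2.1) is a supremum over all finite shapes. In the following two cases the relevant shapes can be identified.

4.1. *Coordinate directions.* Let $\mu_k$ be the largest adjacency eigenvalue among subgraphs of $\mathbb Z^{d-1}$ induced by $k$ sites, and put $\alpha_k=\operatorname{arccosh}(d-\mu_k/2)>0$. Along an axis, straight cylinders are optimal.

PROPOSITION 2. *We have*

$$V(e_1)=\int_0^1\max_{k\ge1}\frac{(1-ku)_+}{\alpha_k}\,du .$$

Small values of $u$ describe the wide base of the tentacle. Values near $1$ describe its tip, which is a single row of sites.

4.2. *High dimensions.* For large $d$ the lower bound in (2.3) becomes sharp.

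PROPOSITION 3. *As $d\to\infty$, $\ \sup_{|e|=1}\big|\,2V(e)\log d-|e|_\infty^2\,\big|\to0$.*

Hence the constant in (1.3) is asymptotic to $\sqrt{2d/\log d}$, and every maximizer of $V$ is within $o(1)$ of some $\pm e_j$. In high dimensions the extremes therefore detect the lattice, although the limit shape is a ball. We do not know whether $V^*=V(e_1)$ exactly, and no proof below depends on this.

**5. Proofs.** Besides (1.2) we quote two random walk estimates (Lawler and Limic [12], Theorem 4.3.1 and Lemma 6.3.7):

$$(5.1)\qquad G(x)=\frac{2}{(d-2)\omega}|x|^{2-d}+O(|x|^{-d}),$$

$$(5.2)\qquad \mathbb P_0\{X\text{ first leaves }B_\rho\text{ at }w\}\ge c\rho^{1-d},\qquad w\in\partial B_\rho .$$

Let $\mathcal S_n$ be the event in (1.2), with $\gamma$ fixed and as large as needed. An event is *negligible* if its probability is at most $\exp(-\ell^{2+c})$ for large $n$. This is smaller than every power of $r=\exp(\ell^2)$.

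We also need the process stopped on leaving $B_\rho$. Put $A^\rho(0)=\emptyset$, let $Z_i^\rho$ be the first site of $X^i$ outside $A^\rho(i-1)$, and add this site to the stopped cluster only if it lies in $B_\rho$. By induction, $Z^\rho_i\in A(i)$ and $A^\rho(i)\subset A(i)$. Call walker $i$ *free* if $Z_i^\rho\notin B_\rho$. A free walker does not settle in the original process before it exits $B_\rho$. The stopped process depends only on the trajectories up to their first exits from $B_\rho$.

5.1. *Kernel sums and flatness of the bulk.* We begin with a martingale inequality and two mean value estimates.

LEMMA 1. *Let $0\in D\subset\mathbb Z^d$. Assume $\Delta\psi\le0$ on $D$ and $|\psi|\le1/2$ on $D\cup\partial D$. Then*

$$\mathbb P\Big\{A(n)\subset D,\ \sum_{i=1}^n(\psi-\psi^2)(Z_i)\ge n\psi(0)+t\Big\}\le\exp(-t).$$

*If $D=B_\rho$, the same bound holds for the sites $Z_i^\rho$, without the restriction $A(n)\subset D$.*

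PROOF. On $\{A(i-1)\subset D\}$, optional stopping gives $\mathbb E[1+\psi(Z_i)|\mathcal F_{i-1}]\le1+\psi(0)\le\exp\psi(0)$. Hence

$$\mathbf 1_{A(i)\subset D}\exp(-i\psi(0))\prod_{j\le i}(1+\psi(Z_j))$$

is a supermartingale. Apply Markov's inequality and $\log(1+x)\ge x-x^2$ for $|x|\le1/2$. The stopped process is treated in the same way. $\square$

Let $G_\rho$ be the Green function of the walk killed on leaving $B_\rho$, extended by zero. The auxiliary function in the next proof is the one used by Levine and Peres [13].

LEMMA 2. *Let $\rho$ be large.*

(i) *If $\Delta f=0$ on $B_\rho$, then $|\sum_{B_\rho}f-\omega\rho^df(0)|\le C\sum_{\partial B_\rho}|f|$.*

(ii) *If $\zeta\in B_\rho$ and $s=\rho-|\zeta|\le\rho/2$, then*

$$\omega\rho^dG_\rho(0,\zeta)-\sum_xG_\rho(x,\zeta)\ge s^2-C,\qquad\sum_xG_\rho(x,\zeta)^2\le C(s+1).$$

PROOF. Put $\Gamma(t)=t^2+2\rho^dt^{2-d}/(d-2)$ and $\Phi(x)=|x|^2+\omega\rho^dG(x)-\Gamma(\rho)$. Then $\Delta\Phi=1-\omega\rho^d\mathbf 1_{\{0\}}$. By (5.1), $\Phi(x)=\Gamma(|x|)-\Gamma(\rho)+O(1)$ for $|x|\ge\rho/2$. We have $\Gamma'(\rho)=0$ and $2\le\Gamma''\le C$ on $[\rho/2,\infty)$. So $\Phi(x)\ge(|x|-\rho)^2-C$ for $|x|\ge\rho/2$, and $\Phi(x)=O(1)$ for $||x|-\rho|\le1$.

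(i) The difference to be bounded equals

$$\sum_{B_\rho}(f\Delta\Phi-\Phi\Delta f)=\frac1{2d}\sum_{x\in B_\rho,\ x'\notin B_\rho,\ x\sim x'}[f(x)\Phi(x')-\Phi(x)f(x')].$$

Let $I$ be the set of sites of $B_\rho$ adjacent to $\partial B_\rho$. From $I$ the walk exits at once with probability at least $1/(2d)$, so $\sum_{x\in I}G_\rho(x,w')\le2d$ for every $w'$. Also, for $x\in B_\rho$,

$$(5.3)\qquad f(x)=\frac1{2d}\sum_{w\in\partial B_\rho}f(w)\sum_{w'\sim w}G_\rho(x,w').$$

Thus $\sum_I|f|\le2d\sum_{\partial B_\rho}|f|$, and (i) follows.

(ii) Let $\tau$ be the exit time from $B_\rho$. The first claim follows from $\sum_xG_\rho(\zeta,x)\Delta\Phi(x)=\mathbb E_\zeta\Phi(X_\tau)-\Phi(\zeta)$.

The projection of $X$ on $\zeta/|\zeta|$ has centered steps, bounded by $1$, of variance $1/d$. The gambler's ruin estimate therefore gives $\mathbb P_\zeta\{\tau>t\}\le C(s+1)(t+1)^{-1/2}$. Splitting a path into three parts and reversing the last, we see that the killed transition kernel satisfies

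$$p_t(\zeta,\zeta)\le C(t+1)^{-3/2}\min\{1,(s+1)^2/(t+1)\}.$$

Hence $\sum_xG_\rho(x,\zeta)^2=\sum_t(t+1)p_t(\zeta,\zeta)\le C(s+1)$. $\square$

The next lemma says that, outside $B_r$, the cluster has small density on the scale $\ell$.

LEMMA 3. *Fix $J>0$. There is $C$ such that, uniformly over $r\le|z|\le r+a\ell$, the following event is negligible:*

$$\mathcal S_n\cap\big\{|A(n)\cap B(z,J\ell)\setminus B_r|>C\ell^{d-1/5}\big\}.$$

PROOF. We first show that there are few holes. Call $\zeta$ deep if $r-a\ell\le|\zeta|\le r-\ell^{4/5}$. Take $k=\lceil\ell^{3/2}\rceil$ distinct deep sites $\zeta_j$, and put $f=\sum_jG_r(\cdot,\zeta_j)$. Then $\Delta f\ge0$ away from these sites. By (5.1), $0\le f\le Ck^{2/d}\le C\ell$. Let $\psi=-cf/\ell$, with $c$ so small that $|\psi|\le1/2$. The $Z_i$ are distinct, so Lemma 2(ii) gives the deterministic bounds

$$\sum_{i\le n}\psi(Z_i)-n\psi(0)\ge\frac{ck}{\ell}(\ell^{8/5}-C),\qquad\sum_{i\le n}\psi(Z_i)^2\le\frac{Ck^2\ell}{\ell^2}\le C\ell^2 .$$

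By Lemma 1, all $k$ sites are vacant with probability at most $\exp(-c\ell^{21/10})$. There are $\exp\{O(k\log\ell)\}$ ways to choose them in $B(z,\ell^2)$. So, outside a negligible event, this ball contains fewer than $k$ vacant deep sites.

Next choose a site $y$ within distance $\sqrt d$ of $(r+2a\ell)z/|z|$, and define

$$K(x)=\sum_{j=1}^d\frac{y_j}{|y|}[G(x-y+e_j)-G(x-y)]-\frac{d-2}{2|y|}G(x-y).$$

This function is harmonic on $D=B_{r+a\ell}$. By (5.1),

$$K(x)=\frac{|y|^2-|x|^2}{\omega|y|\,|x-y|^d}+O(|x-y|^{-d}).$$

On $D\cup\partial D$ it is thus positive and comparable to $(|y|-|x|)|x-y|^{-d}$. It follows that $K\le C\ell^{1-d}$ there, that $K\ge c\ell^{1-d}$ on $D\cap B(z,J\ell)$, and that $\sum_DK^2\le C\ell^{2-d}$. Moreover, on a shell of unit width with radius in $[r-a\ell,r+1]$, the sum of $K$ is $O(1)$. The sites of the shell outside $B(z,\ell^2)$ contribute $O(1/\ell)$.

Apply Lemma 1 with $\psi=\ell^{3/2}K$ and $t=\ell^{21/10}$, and then Lemma 2(i). On $\mathcal S_n$, outside a negligible event,

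$$\sum_{A(n)}K\le nK(0)+C\ell^{3/5}\le\sum_{B_r}K+C\ell^{3/5}.$$

Divide the vacant sites of $B_r$ into those that are not deep, the deep ones in $B(z,\ell^2)$, and the rest. We obtain

$$\sum_{A(n)\setminus B_r}K\le\sum_{B_r\setminus A(n)}K+C\ell^{3/5}\le C(\ell^{4/5}+k\ell^{1-d}+1+\ell^{3/5})\le C\ell^{4/5}.$$

The lower bound on $K$ completes the proof. $\square$

We shall also need a supply of free walkers. For $\Lambda\subset\partial B_\rho$ let $N_\Lambda=\#\{i\le n:Z_i^\rho\in\Lambda\}$.

LEMMA 4. *Fix $\epsilon>0$ and let $r/2\le\rho\le r-\epsilon\ell$. There is $c_1>0$, depending only on $d$, such that the event $\{N_\Lambda<c_1\epsilon\ell|\Lambda|\}$*

(i) *has probability at most $1/2$ for large $n$, if $|\Lambda|$ stays bounded;*

(ii) *is negligible, if $|\Lambda|/r^{d-1}$ stays bounded away from zero.*

PROOF. Assume $\Lambda\neq\emptyset$. Let $\varphi$ be harmonic on $B_\rho$ and equal to $\mathbf 1_\Lambda$ on $\partial B_\rho$. By Lemma 2(i) and (5.2), for large $n$,

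$$n\varphi(0)-\sum_{B_\rho}\varphi\ge(n-\omega\rho^d)\varphi(0)-C|\Lambda|\ge4c_1\epsilon\ell|\Lambda|.$$

Apply Lemma 1 to the stopped process with $\psi=-\lambda\varphi$, where $0<\lambda\le1/2$. Each site of $B_\rho$ occurs at most once among the $Z_i^\rho$. So, with probability at least $1-\exp(-t)$,

$$2N_\Lambda\ge4c_1\epsilon\ell|\Lambda|-\lambda\sum_{B_\rho}\varphi^2-t/\lambda .$$

For (i), take $\lambda=1/2$ and $t=1$, and note that $\sum_{B_\rho}\varphi^2\le C|\Lambda|^2$ by (5.3) and Lemma 2(ii). For (ii), take $\lambda=1/r$ and $t=\ell^3$, and use $\sum_{B_\rho}\varphi^2\le Cr^d$. $\square$

5.2. *The cost of a tentacle.* The results of this subsection concern a single walk. We start with a rough bound, proved by a shell argument in the spirit of [7, 11].

LEMMA 5. *For each integer $3\le p\le d$ there is $c_p>0$, depending only on $p$, such that every link satisfies $b(S,y)\ge c_p(|y|^p/|S|)^{1/(p-1)}$.*

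PROOF. In this proof constants depend only on $p$. With $\vartheta_j$ independent and uniform on $[0,2\pi]$,

$$\mathbb P_0\{X_{2t}=x\}\le\mathbb P_0\{X_{2t}=0\}=\mathbb E\Big(d^{-1}\sum_{j=1}^d\cos\vartheta_j\Big)^{2t}.$$

By Jensen's inequality the right side is nonincreasing in $d$. It is therefore at most $Ct^{-p/2}$, and $G(0)\le C$. Since $q(S,y)\le G(y)/G(0)\le1-1/G(0)$, we have $b(S,y)\ge c$.

Put $w=(M|S|/|y|)^{1/(p-1)}\ge M^{1/(p-1)}$, where $M$ is a large constant. It suffices to prove $b(S,y)\ge c|y|/w$, and we may assume $|y|\ge8w$. Consider the annuli $2(j-1)w\le|x|<2jw$ for $1\le j\le k=\lfloor|y|/(2w)\rfloor$. At least half of them contain at most $2|S|/k\le8w^p/M$ sites of $S$.

In such an annulus, run the walk for $2\lfloor w^2/100\rfloor$ steps from the time it first reaches radius $(2j-1)w$. By Doob's inequality it leaves the annulus during these steps with probability at most $1/4$. It ends at a site of $S$ in the annulus with probability at most $C/M\le1/4$. So, with conditional probability at least $1/2$, it leaves $S$ before reaching radius $2jw$. Hence $q(S,y)\le2^{-k/2}$. $\square$

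PROOF OF PROPOSITION 1. Lemma 5 with $p=3$ and Young's inequality give, with $b=b(S,y)$,

$$|y|\le C|S|^{1/3}b^{2/3}\le u|S|+C_0u^{-1/2}b .$$

This proves both upper bounds. If $\eta=|e-e'|$, the same inequality and (2.2) give $v_e((1+\eta)u)\le v_{e'}(u)+\eta C_0u^{-1/2}$. So $V(e)\le(1+\eta)(V(e')+2C_0\eta)$, and $V$ is Lipschitz.

Let $\cosh\alpha=d$. The link $S=\{0,e_1,\ldots,(k-1)e_1\}$, $y=ke_1$, has $q(S,y)=\sinh\alpha/\sinh((k+1)\alpha)$. Choosing the best axis and sign and letting $k\to\infty$ gives $v_e(u)\ge(|e|_\infty-u)_+/\alpha$. Integrate to obtain (2.3). $\square$

For finite sets $T\subset U$ let $H_{U,T}$ equal $1$ outside $U$, vanish on $U\setminus T$, and be harmonic on $T$. If $G'$ is the Green function of the walk killed on $U\setminus T$, then for $w\notin U$ and $x\in T$,

$$(5.4)\qquad\mathbb P_w\{X\text{ visits }x\text{ before }U\setminus T\}\le G'(w,x)=G'(x,w)\le G(0)H_{U,T}(x).$$

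Thus $-\log H_{U,T}(x)$ measures the cost of bringing a walker to $x$. The next lemma bounds the total cost from below for an arbitrary set $T$, which may branch or have several entrances.

LEMMA 6. *Let $z\in T\subset U$, assume that $H=H_{U,T}$ is positive on $T$, and put $\beta=-\log H$. Let $m\ge1$ and $m'=m+\log(8d^2|T|)$. There is a site $x^*\notin U$ such that, for every unit vector $e$,*

$$[e\cdot(z-x^*)]^2\le4V(e)\Big(\frac{m'}m\Big)^2\sum_{x\in T}[\beta(x)+2m].$$

PROOF. We cut $T$ along level sets of $\beta$. For $\theta\in[0,m)$ and integers $k\ge0$ put

$$L_k=km-\theta,\qquad T_k=\{x\in T:L_k\le\beta(x)<L_{k+1}+1\}.$$

If $x\in T_k$, then $(k+1)m\le\beta(x)+2m$. Averaged over $\theta$, the number of sets $T_k$ containing a given site is at most $1+1/m\le m'/m$. We can therefore fix $\theta$ so that

$$(5.5)\qquad\sum_k(k+1)m|T_k|\le\frac{m'}m\,\Sigma,\qquad\text{where }\Sigma=\sum_{x\in T}[\beta(x)+2m].$$

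Let $x\in T$, and let $k\ge0$ satisfy $L_k\le\beta(x)<L_{k+1}$. Then $H(x)$ is the expected value of $H$ at the exit of the walk from $T_k$. Exits to $U\setminus T$ contribute nothing. Exits to sites of $T$ with $\beta\ge L_{k+1}+1$ contribute less than $H(x)/2$. There are at most $2d|T|$ exit sites. So some exit site $x'$ either lies outside $U$ or lies in $T$ with $\beta(x')<L_k$, and satisfies

$$q(T_k-x,x'-x)\,H(x')\ge\frac{H(x)}{4d|T|}.$$

Since $x'$ has a neighbor in $T_k$, at which $H$ is harmonic, $H(x')\le2d\exp(-L_k)$. Also $H(x)\ge\exp(-L_{k+1})$. Hence the link $(T_k-x,x'-x)$ has cost at most $m'$.

Start at $z$ and repeat this step. The index $k$ strictly decreases, and for $k=0$ the step must leave $U$. So we arrive at a site $x^*\notin U$, using each $k$ at most once.

For $t>0$, apply (2.2) with $u=(k+1)m/t$ to the link of index $k$. Monotonicity gives $\sum_{k\ge0}v_e((k+1)m/t)\le tV(e)/m$. Summing over the links and using (5.5),

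$$e\cdot(x^*-z)\le\frac{m'}m\Big(\frac\Sigma t+tV(e)\Big).$$

Minimize over $t$, and apply the result to both $e$ and $-e$. $\square$

The constant in Lemma 6 is attained.

LEMMA 7. *Fix a unit vector $e$ and $0<W<V(e)$. There is $C_1$ such that, for every large $h$, there are sites $x_1=0,x_2,\ldots,x_N$, not necessarily distinct, with $N\le C_1h$, $|x_N|\le C_1h$, $e\cdot x_N=h+O(1)$ and*

$$\prod_{k=1}^N\mathbb P_0\{X\text{ reaches }x_k,\text{ visiting only }x_1,\ldots,x_{k-1}\text{ before}\}\ge\exp\Big(-\frac{h^2}{4W}\Big).$$

PROOF. There are countably many links. By monotone convergence, we can restrict the supremum in (2.1) to a finite family so that the resulting function $w(u)$ has integral $W'>W$. We may take each $S$ connected, since only the component of $0$ affects $q$. There are $0=u_0<\cdots<u_J\le1$ and links $(S_j,y_j)$, with costs $b_j$, such that

$$w(u)=(e\cdot y_j-u|S_j|)/b_j\ \text{ on }[u_{j-1},u_j],\qquad w=0\ \text{ on }[u_J,\infty).$$

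Put $t=h/(2W')$. For $j=1,\ldots,J$ in turn, lay down $\lfloor t(u_j-u_{j-1})/b_j\rfloor$ translates of link $j$, each rooted at the endpoint of the preceding one. List the sites translate by translate. Within a translate, begin with its root and let each further site be adjacent to one listed before it in that translate. End the list with the final endpoint. Then $N$ and $|x_N|$ are $O(h)$. Since $-\int uw'(u)\,du=W'$,

$$e\cdot x_N=t\int_0^{u_J}[w(u)-uw'(u)]\,du+O(1)=h+O(1).$$

To reach a site in translate number $i=0,1,\ldots$ of link $j$, the walk may cross all preceding translates and then follow a fixed path of bounded length. This has probability at least $\exp(-tu_{j-1}-ib_j-C)$. The negative logarithm of the product is therefore at most

$$t^2\sum_j\frac{|S_j|}{b_j}\int_{u_{j-1}}^{u_j}u\,du+O(t)=t^2W'+O(t)=\frac{h^2}{4W'}+O(h).\qquad\square$$

5.3. *Proofs of Theorems 1 and 2.* We first give an upper bound that is uniform in the site.

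PROPOSITION 4. *Fix $\xi,\epsilon>0$. For all large $n$ and all $z$ with $|z|\ge r+\xi\ell$,*

$$\mathbb P\{z\in A(n)\}\le r^{-\xi^2/(4V(z/|z|))+\epsilon}.$$

PROOF. Put $e=z/|z|$ and take $\gamma>\xi^2/(4\min V)$. By (1.2) we may assume $|z|<r+a\ell$ and work on $\mathcal S_n$. Fix $\eta\in(0,\xi)$, put $J=\xi(V^*/\min V)^{1/2}$, and define

$$U=B(z,J\ell)\setminus B_{r+\eta\ell},\qquad U'=B(z,2J\ell)\setminus B_r,\qquad U''=B(z,3J\ell).$$

A *visitor* is a walker that enters $U''$ no later than it settles. Its entrance site lies outside $U'$. Given the whole trajectories of earlier walkers and its own past, the continuation of the $j$th visitor from that site is a simple random walk. Conditional probabilities below refer to this information.

*Step 1. There are few visitors.* Put $J'=3J+a$. By the invariance principle, a continuation has conditional probability at least $c$ of having advanced $J'\ell$ in direction $e$ when it first reaches distance $2J'\ell$ from its start. It is then outside $B_{r+a\ell}$. On $\mathcal S_n$, every such visitor among the first $n$ walkers settles within distance $C\ell$ of $z$, so there are at most $C\ell^d$ of them. Let $M=\lceil\ell^{d+1}\rceil$. By comparison with a binomial variable, the event that $\mathcal S_n$ holds and the first $n$ walkers include $M$ visitors has probability at most $\exp(-cM)$. It is negligible.

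*Step 2. Few visitors settle in $U$.* By Lemma 3 we may restrict to $|A(n)\cap U'|\le N_0=C\ell^{d-1/5}$. Suppose a visitor finds the occupied set $S$ in $U'$, with $|S|\le N_0$. By (5.4), it settles at a given $x\in U$ with conditional probability at most

$$G(0)H_{U',S\cup\{x\}}(x)\le G(0)\sum_{y\in\partial U'}q\big((S\cup\{x\})-x,\ y-x\big).$$

Here $|y-x|\ge\eta\ell$. Put $\sigma=1/(10(d-1))$. Lemma 5 with $p=d$ shows that such a visitor settles in $U$ with conditional probability at most $\exp(-c\ell^{2\sigma})$. Let $N_1=\lceil\ell^{2-\sigma}\rceil$. The probability that $N_1$ of the first $M$ visitors find $|S|\le N_0$ and settle in $U$ is at most

$$M^{N_1}\exp(-cN_1\ell^{2\sigma})\le\exp(-c'\ell^{2+\sigma}).$$

So we may also restrict to $|A(n)\cap U|\le N_1$.

*Step 3. Summation over shapes.* Fix $T$ with $z\in T\subset U$ and $|T|\le N_1$. If $A(n)\cap U=T$, then each $x\in T$ is filled by a different visitor, whose continuation visits $x$ before $U\setminus T$. Sum over the assignments of visitors to sites, and apply (5.4) successively:

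$$(5.6)\qquad\mathbb P\{A(n)\cap U=T,\text{ at most }M\text{ visitors by time }n\}\le[MG(0)]^{N_1}\prod_{x\in T}H_{U,T}(x).$$

If the product is nonzero, apply Lemma 6 with $m=(\log\ell)^2$. Then $m'/m\to1$ and $mN_1=o(\ell^2)$. The site $x^*\notin U$ satisfies either $|x^*|<r+\eta\ell$ or $|z-x^*|\ge J\ell$. In the first case $e\cdot(z-x^*)\ge(\xi-\eta)\ell$. In the second we use the lemma in the direction of $z-x^*$, and note that $J^2/V^*\ge\xi^2/V(e)$. In both cases

$$\sum_{x\in T}\beta(x)\ge\Big[\frac{(\xi-\eta)^2}{4V(e)}-o(1)\Big]\ell^2,$$

uniformly in $z$ and $T$. The number of sets $T$ and the prefactor in (5.6) are both $\exp\{O(N_1\log\ell)\}=r^{o(1)}$. Taking $\eta$ small finishes the proof. $\square$

For the lower bounds we arrange free walkers into teams. Take the sites of Lemma 7, a lattice cube $Q$ of fixed side $s$, and a site $o\in Q$. A *team* for the window $Q$ consists of $s^d+N$ free walkers, of index at most $n$, whose exit sites from $B_\rho$ lie in $Q$.

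We give the members targets in order of index. Each of the first $s^d$ members receives a site of $Q$ that is nearest to its exit site, in graph distance, among those not yet assigned. The others receive $o+x_1,\ldots,o+x_N$. The team *succeeds* if every member, starting from its exit site, reaches its target and visits only earlier targets before doing so.

On success, induction shows that no member settles before reaching its target. So all targets become occupied, and $o+x_N\in A(n)$. Each of the first members can follow a shortest path in $Q$ to its target, and each later member can begin with a shortest path in $Q$ to $o$. Hence, given the trajectories up to their exits from $B_\rho$, a team succeeds with probability at least

$$(5.7)\qquad(2d)^{-ds(s^d+N)}\exp\Big(-\frac{h^2}{4W}\Big)=\exp\Big(-\frac{h^2}{4W}-O(h)\Big).$$

Disjoint teams succeed conditionally independently.

PROOF OF THEOREM 1. The upper bound follows from Proposition 4 and the continuity of $V$.

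For the lower bound, fix $\epsilon>0$ and $0<W<V(e)$, and apply Lemma 7 with $h=(\xi+2\epsilon)\ell$. Put $o=z_n-x_N$ and $\rho=|o|$. Then $(r-\rho)/\ell\to2\epsilon$. Let $Q$ be the cube of odd side $s$ centered at $o$, and let $\Lambda=Q\cap\partial B_\rho$.

Consider lattice lines parallel to the axis of the largest coordinate of $o$ in absolute value. For large $s$ and $n$, each such line passing within distance $cs$ of $o$ meets $\Lambda$. So $|\Lambda|\ge cs^{d-1}$, with $c$ independent of $s$. If $s$ is fixed large enough, then $c_1\epsilon\ell|\Lambda|\ge s^d+C_1h$ for large $n$. By Lemma 4(i), a team exists with probability at least $1/2$. By (5.7),

$$\mathbb P\{z_n\in A(n)\}\ge r^{-(\xi+2\epsilon)^2/(4W)-o(1)}.$$

Let $\epsilon\downarrow0$ and $W\uparrow V(e)$. $\square$

We now use many disjoint windows at once.

PROPOSITION 5. *Fix $\xi>0$ and $\kappa<d-1-\xi^2/(4V_\Theta)$, and put $n'=\lfloor\omega(r-\ell^2)^d\rfloor$. For large $n$, with probability at least $1-r^{-2d}$,*

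$$\mathbb P\{\delta_\Theta(n)\ge\xi\ell\mid\mathcal F_{n'}\}\ge(1-r^{-2d})[1-\exp(-r^\kappa)].$$

PROOF. Choose $e\in\Theta$, $0<W<V(e)$ and $\epsilon>0$ with $\kappa<d-1-(\xi+3\epsilon)^2/(4W)$. Apply Lemma 7 with $h=(\xi+3\epsilon)\ell$, and put

$$\rho=r-\epsilon\ell,\qquad\Lambda=\{w\in\partial B_\rho:|w/|w|-e|\le\eta\}.$$

For $o\in\Lambda$ we have $|o+x_N|\ge\rho+h-\eta C_1h-O(1)$. Fix $\eta>0$ so small that, for large $n$, every such site $o+x_N$ has norm at least $r+\xi\ell$ and direction in $\Theta$. Note that $|\Lambda|\ge cr^{d-1}$.

Let $\mathcal G$ be generated by $\mathcal F_{n'}$ and by the first $n$ trajectories up to their exits from $B_\rho$. The event

$$F=\{A(n')\subset B_\rho,\ N_\Lambda\ge c_1\epsilon\ell|\Lambda|\}$$

belongs to $\mathcal G$. By (1.2) at time $n'$ and Lemma 4(ii), $\mathbb P(F^c)\le r^{-4d}$. On $F$, all free walkers have index greater than $n'$.

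Partition $\mathbb Z^d$ into cubes of side $s$. At most $C(r/s)^{d-1}$ of them meet $\Lambda$. In each of these choose $o\in Q\cap\Lambda$, and split the free walkers exiting in $Q\cap\Lambda$ into as many teams as possible, in order of index. A team has at most $2C_1h$ members for large $n$. On $F$ the number of teams is thus at least

$$\frac{N_\Lambda}{2C_1h}-C(r/s)^{d-1}\ge(c-Cs^{1-d})r^{d-1},$$

where $c$ and $C$ do not depend on $s$. Fix $s$ so that the coefficient is positive.

Each walker feeds at most one window and one team. Given $\mathcal G$, on $F$, the teams therefore succeed independently, each with probability at least (5.7). All of them fail with probability at most $\exp(-r^\kappa)$. Finally, Markov's inequality shows that $\mathbb P(F^c|\mathcal F_{n'})\le r^{-2d}$ with probability at least $1-r^{-2d}$. $\square$

PROOF OF THEOREM 2. Let $\xi^2>4(d-1)V_\Theta$. Sum Proposition 4 over the $O(r^{d-1}\ell)$ sites with $r+\xi\ell\le|z|<r+a\ell$ and direction in $\Theta$. Together with (1.2), this gives $\mathbb P\{\delta_\Theta(n)\ge\xi\ell\}\to0$.

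Let $\xi^2<4(d-1)V_\Theta$. Proposition 5 applies with some $\kappa>0$, and gives

$$\mathbb P\{\delta_\Theta(n)<\xi\ell\}\le2r^{-2d}+\exp(-r^\kappa),$$

which is summable in $n$. This proves convergence in probability and bounds the lower limit from below. The opposite bound on the lower limit holds because some subsequence converges almost surely.

Let $\xi^2>4dV_\Theta$. For a distant site $z$, let $n(z)$ be the largest $n$ with $r+\xi\ell\le|z|$. The corresponding radius is asymptotic to $|z|$. By Proposition 4, the probabilities $\mathbb P\{z\in A(n(z))\}$ are summable over the sites with direction in $\Theta$. Since the clusters increase, almost surely $\delta_\Theta(n)<\xi\ell$ for all large $n$.

Finally let $\xi^2<4dV_\Theta$, so that Proposition 5 applies with some $\kappa\in(-1,0)$. For large $R$, choose $k\ge cR/\log R$ times $n_1<\cdots<n_k$, with radii in $[R,2R]$, such that $n_{j-1}\le n_j'$. By successive conditioning, the probability that $\delta_\Theta<\xi\ell$ at all these times is at most

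$$(1-cR^\kappa)^k+kR^{-2d}\to0 .$$

Hence $\delta_\Theta(n)\ge\xi\ell$ infinitely often, almost surely. $\square$

5.4. *Proofs for the examples.* Joining $k$ translates of a link $(S,y)$ gives a link with endpoint $ky$, at most $k|S|$ sites and cost at most $kb(S,y)$. Letting $k\to\infty$, we see that for $v\ge0$,

$$(5.8)\qquad e\cdot y\le u|S|+v\,b(S,y)+C\log(|S|+1)\ \text{ for all links}\quad\Longrightarrow\quad v_e(u)\le v .$$

PROOF OF PROPOSITION 2. Write $\bar v(u)=\max_k(1-ku)_+/\alpha_k$. We show that $v_{e_1}=\bar v$.

Let $\Omega\subset\mathbb Z^{d-1}$ attain $\mu_k$, with eigenvector $\varphi\ge0$ extended by zero. After a translation, $\varphi(0)>0$. The function $\sinh(\alpha_k(x_1+1))\varphi(x_2,\ldots,x_d)$ is harmonic on $S=\{0,\ldots,j-1\}\times\Omega$. It vanishes on $\partial S$ except where $x_1=j$. By optional stopping, some $y$ with $y_1=j$ has $b(S,y)\le j\alpha_k+O(1)$. Letting $j\to\infty$ gives $v_{e_1}\ge\bar v$.

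The converse is a discrete form of Carleman's method of cross-sections. Take a link with $y_1>0$. Let $H(x)$ be the probability that the walk from $x$ reaches $y$ and visits only sites of $S$ before. Let $k_j$ be the number of sites of $S$ in the hyperplane $x_1=j$, and let $f_j$ be the Euclidean norm of $H$ on that hyperplane. For $j<y_1$ with $k_j\ge1$, harmonicity and the Cauchy–Schwarz inequality give

$$f_{j-1}+f_{j+1}\ge(2d-\mu_{k_j})f_j=2\cosh(\alpha_{k_j})f_j .$$

If $j<y_1$ and $k_j=0$, then $f_j=0$. Thus $(f_j)_{j\le y_1}$ is convex and vanishes far to the left, so it is nondecreasing. It vanishes at some $j\in[-|S|,-1]$. Putting $D_j=f_{j+1}^2-f_j^2$, we get $D_{-1}\ge f_0^2/|S|\ge q(S,y)^2/|S|$.

For $0\le j<y_1$ we have $k_j\ge1$ and $f_j>0$. The identity

$$(2\cosh\alpha-t)^2-1-\exp(2\alpha)(1-t^2)=[1+\exp(2\alpha)]\,[t-\exp(-\alpha)]^2,$$

with $t=f_{j-1}/f_j$, shows that $D_j\ge\exp(2\alpha_{k_j})D_{j-1}$. Since $D_{y_1-1}\le|S|+1$, it follows that

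$$\sum_{j=0}^{y_1-1}\alpha_{k_j}\le b(S,y)+\log(|S|+1).$$

Sum the inequalities $1\le uk_j+\bar v(u)\alpha_{k_j}$ over these $j$, and apply (5.8). $\square$

PROOF OF PROPOSITION 3. By (2.3), only the upper bound is needed. Put $m=|e|_\infty$, and divide space into the slabs $jm\le e\cdot x<(j+1)m$. One step of the walk changes the slab index by at most one.

Take a link, let $k_j$ count the sites of $S$ in slab $j$, and put $J=\lfloor e\cdot y/m\rfloor$. For $1\le j\le J-2$ we have $\bar k_j=(k_{j-1}+k_j+k_{j+1})/3\ge1$. On the event defining $q(S,y)$, the step after the first visit to slab $j$ must land in $S$. This has conditional probability at most $3\bar k_j/(2d)$. Hence

$$b(S,y)\ge\sum_{j=1}^{J-2}\Big(\log\frac{2d}{3\bar k_j}\Big)_+ .$$

Let $3/(2d)<u\le1$. Treating the cases $u\bar k_j\ge m$ and $u\bar k_j<m$ separately, we find

$$m\le u\bar k_j+\frac{(m-u)_+}{\log(2du/3)}\Big(\log\frac{2d}{3\bar k_j}\Big)_+ .$$

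Sum over $j$, and use $e\cdot y\le(J-2)m+3$ and (5.8). This gives $v_e(u)\le(m-u)_+/\log(2du/3)$. Apply this bound for $u\ge u_0=(\log d)^{-4}$, and Proposition 1 for $u<u_0$. For large $d$,

$$V(e)\le\frac{2C_0}{(\log d)^2}+\frac{m^2}{2\log(2du_0/3)},$$

which proves the claim. $\square$

## REFERENCES

[1] Asselah, A. and Gaudillière, A. (2013). From logarithmic to subdiffusive polynomial fluctuations for internal DLA and related growth models. *Ann. Probab.* **41** 1115–1159.

[2] Asselah, A. and Gaudillière, A. (2013). Sublogarithmic fluctuations for internal DLA. *Ann. Probab.* **41** 1160–1179.

[3] Asselah, A. and Gaudillière, A. (2014). Lower bounds on fluctuations for internal DLA. *Probab. Theory Related Fields* **158** 39–53.

[4] Bou-Rabee, A., Silvestri, V. and Yadin, A. (2026). Gaussian fluctuations for internal DLA on cylinders. arXiv:2604.21142.

[5] Dembo, A. and Junge, M. (2026). Diffusion-limited aggregation: Boundary, vacancies and shape exclusion. arXiv:2610.37625.

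[6] Diaconis, P. and Fulton, W. (1991). A growth model, a game, an algebra, Lagrange inversion, and characteristic classes. *Rend. Sem. Mat. Univ. Politec. Torino* **49** 95–119.

[7] Jerison, D., Levine, L. and Sheffield, S. (2012). Logarithmic fluctuations for internal DLA. *J. Amer. Math. Soc.* **25** 271–301.

[8] Jerison, D., Levine, L. and Sheffield, S. (2013). Internal DLA in higher dimensions. *Electron. J. Probab.* **18** no. 98.

[9] Jerison, D., Levine, L. and Sheffield, S. (2014). Internal DLA and the Gaussian free field. *Duke Math. J.* **163** 267–308.

[10] Lawler, G. F. (1995). Subdiffusive fluctuations for internal diffusion limited aggregation. *Ann. Probab.* **23** 71–86.

[11] Lawler, G. F., Bramson, M. and Griffeath, D. (1992). Internal diffusion limited aggregation. *Ann. Probab.* **20** 2117–2140.

[12] Lawler, G. F. and Limic, V. (2010). *Random Walk: A Modern Introduction.* Cambridge Univ. Press.

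[13] Levine, L. and Peres, Y. (2009). Strong spherical asymptotics for rotor-router aggregation and the divisible sandpile. *Potential Anal.* **30** 1–27.

[14] Meakin, P. and Deutch, J. M. (1986). The formation of surfaces by diffusion limited annihilation. *J. Chem. Phys.* **85** 2320–2325.

[15] Shlosman, S. B. (2001). The Wulff construction in statistical mechanics and combinatorics. *Russian Math. Surveys* **56** 709–738.

[16] Zhao, Z. and Wu, W. B. (2008). Confidence bands in nonparametric time series regression. *Ann. Statist.* **36** 1854–1878.
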